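\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tl}{\widetilde}
\newcommand{\act}{\triangleright}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
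\newcommand{\ra}{\rangle}

\title{Property (T) for quantum symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $0<q<1$ a quantum symmetric pair gives rise to a quantum symmetric space and to a quantum analogue of a real semisimple Lie group. We prove that this quantum group has Kazhdan's property (T) if the restricted root system has no component of rank one. This was previously known for the analogues of complex groups. It follows that equivariant Markov semigroups on the corresponding quantum symmetric spaces have bounded generators. The proof rests on a uniform estimate for spherical vectors. We obtain it by factorising their extremal components into contributions of Satake diagrams of rank one, along reduced expressions in the restricted Weyl group.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
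Let $\lie g$ be a complex semisimple Lie algebra and let $\lie k$ be the fixed Lie subalgebra of an involution. The pair $(\lie g,\lie k)$ determines a compact symmetric space and a real semisimple Lie group $G$, with a common restricted root system $\Sigma$. If no irreducible component of $\Sigma$ has rank one, then the trivial representation is isolated in the unitary dual of $G$. This is D.~Kazhdan's property (T), see \cite{Kaz}, \cite{BHV}.

G.~Letzter quantised $U(\lie k)$ as a coideal subalgebra $\cB$ of $U_q(\lie g)$, see \cite{Let02}, \cite{Kol14}. For $0<q<1$ and suitable parameters $\cB$ is a $\ast$-subalgebra. The $\cB$-invariant matrix coefficients then form a $\ast$-algebra $\cA$, the algebra of functions on the quantum symmetric space. K.~De Commer combined $\cA$ and $\cB$ into a double which quantises the group algebra of $G$, see \cite{DC24}, \cite{DCDT}. A unitary representation of this quantum real group is an inner product space with compatible actions of $\cA$ and $\cB$. One can hence ask whether Kazhdan's theorem survives quantisation.

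The answer is known for $\lie g=\lie g_0\oplus\lie g_0$ with the flip. Here the double is the Drinfeld double of a compact quantum group, and it quantises a complex group. For $\lie g_0=\lie{sl}_2$ it has the Haagerup property \cite{DFY}. Y.~Arano proved property (T) for $\lie g_0=\lie{sl}_{2n+1}$ in \cite{Ara18}, and then for all simple $\lie g_0$ of higher rank in \cite{Ara17}, by comparison with the classical unitary dual. This gave the first subfactors with property (T) which do not come from discrete groups \cite{PV}. For the other real forms no such comparison is available. The irreducible unitary representations of quantum $SL(2,\mathbb R)$ were classified in \cite{DCDT}, but to our knowledge property (T) has not been established for any quantum real group outside the complex case.

One step of our proof parallels the work of L.~Dobson and S.~Kolb on the quasi $K$-matrix \cite{DK}. This element is defined by a recursion in the simple restricted roots. Dobson and Kolb wrote it as a product of contributions of Satake subdiagrams of rank one, indexed by a reduced expression in the restricted Weyl group $\tl W$. They proved this in many cases, and W.~Wang and W.~Zhang proved it in general \cite{WZ}. The $\cB$-invariant vector of a simple $U_q(\lie g)$-module is given by a recursion of the same shape. Only the extremal components of this vector factorise. We will see that they control all the others.

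\subsection{Results}
The $\cB$-invariant elements of $\cA$ form a commutative algebra $\cH$, the spherical Hecke algebra. The spherical unitary dual $\cS$ is the set of those characters of $\cH$ which extend to $\cB$-invariant states on $\cA$. The counit $\eps\in\cS$ corresponds to the trivial representation. Our main result is the following.

\medskip
\noindent{\bf Theorem A.} (Theorem \ref{thm:T}) \textit{Assume that no irreducible component of $\Sigma$ has rank one. Then $\eps$ is an isolated point of $\cS$, that is, the quantum real group has property (T).}
\medskip

Theorem A covers the quantum analogues of all simple real groups of real rank at least two, for example $SL(n,\mathbb R)$ for $n\ge3$, $Sp(2n,\mathbb R)$ for $n\ge 2$ and the split exceptional groups. It also gives a new proof of Arano's theorem. It has the following consequence for the quantum symmetric space itself.

\medskip
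\noindent{\bf Corollary B.} (Corollary \ref{cor:rigid}) \textit{Under the assumption of Theorem A, equivariant unital completely positive maps of $\cA$ which converge to the identity pointwise converge to it in the completely bounded norm. Every equivariant Markov semigroup on $\cA$ has a bounded generator.}
\medskip

For $q=1$ this is false, as the heat semigroup shows. Equivariant Markov semigroups on quantum homogeneous spaces were studied in \cite{DFW}.

The analytic input holds for every Satake diagram. Let $\cP$ be the set of spherical weights. For $\mu\in\cP$ let $\xi_\mu$ be the invariant vector of the simple module with lowest weight $-\mu$, and let $\xi_\mu[\beta]$ be its component of weight $-\mu+\beta$. We normalise $\|\xi_\mu[0]\|=1$. Let $\tl{\alpha_i}$ denote the simple restricted roots.

\medskip
\noindent{\bf Theorem C.} (Theorem \ref{thm:estimate}) \textit{If $(\gamma,\tl{\alpha_i})<(\rho,\tl{\alpha_i})$ for all $i$, then}
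\[
\sup_{\mu\in\cP}\ \sum_\beta q^{-(\gamma,\beta)}\|\xi_\mu[\beta]\|^2<\infty .
\]

Theorem C is an analogue of Harish-Chandra's estimate for spherical functions. Its proof does not use Letzter's identification of these functions with Macdonald polynomials \cite{Let04}. We first compare the two extremal components of an invariant vector in rank one. In analogy with \cite{DK} we then multiply these ratios along a reduced expression in $\tl W$. Finally we show that the extremal components bound the spectral radius of a matrix coefficient. This last step uses commutation relations due to Ya.~Soibelman \cite{KS}.

The passage from Theorem C to Theorem A follows a classical pattern. If $\eps$ is not isolated, then one obtains a harmonic cocycle, as in the work of Y.~Shalom \cite{Sha}. By Theorem C its length function is linear up to a bounded error. We prove a version of the Mautner phenomenon \cite{Mau}, \cite{HM} which forces the linear part to vanish on each subdiagram of rank one. For quantum complex groups a theorem of Howe--Moore type was obtained by other means in \cite{ALW}.

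\subsection{Organisation}
In Section \ref{sec:prelim} we fix notation and define unitary representations. The factorisation and Theorem C are proved in Section \ref{sec:fact}. Section \ref{sec:T} contains the Mautner phenomenon and the proofs of Theorem A and Corollary B. Three standard facts about matrix coefficients are verified, in our conventions, in Appendix \ref{app}.

\section{Quantum symmetric spaces}\label{sec:prelim}

\subsection{The restricted Weyl group}\label{sec:W}
Let $\alpha_i$ for $i\in I$ be the simple roots of $\lie g$. We write $Q$ for the root lattice, $W$ for the Weyl group and $\rho$ for the half sum of the positive roots. The invariant form is normalised such that $(\alpha,\alpha)=2$ for short roots. For $J\subseteq I$ let $w_J$ be the longest element of the corresponding parabolic subgroup, and set $w_0=w_I$.

Fix a Satake diagram $(I,X,\tau)$ and let $\Theta=-w_X\tau$. Let $\lie a$ be the $(-1)$-eigenspace of $\Theta$ in $\mathbb R Q$. Its dimension $r$ is the rank of the diagram. The simple roots of $\Sigma\subset\lie a$ are $\tl{\alpha_i}=(\alpha_i-\Theta(\alpha_i))/2$ for $i\in I\setminus X$, and $\tl{\alpha_{\tau(i)}}=\tl{\alpha_i}$. Let $Q(2\Sigma)$ be the lattice and $Q^+(2\Sigma)$ the monoid generated by the elements $2\tl{\alpha_i}$. For $i\in I\setminus X$ set
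\[
J_i=\{i,\tau(i)\}\cup X,\qquad \tl{s_i}=w_{J_i}w_X .
\]
The set $J_i$ is a Satake diagram of rank one. By \cite[Section 2]{DK} the elements $\tl{s_i}$ generate a subgroup $\tl W\subseteq W$ which acts on $\lie a$ as the Weyl group of $\Sigma$, and $\tl{s_i}$ acts as the reflection in $\tl{\alpha_i}$.

Any $\nu\in\lie a$ satisfies $(\nu,\alpha_i)=(\nu,\tl{\alpha_i})$ for $i\notin X$ and $(\nu,\alpha_k)=0$ for $k\in X$. Hence every $\tl W$-orbit in $\lie a$ meets the dominant chamber of $W$. In particular, two elements of $\lie a$ which are conjugate under $W$ are conjugate under $\tl W$.

\subsection{Quantum symmetric pairs}
Fix $0<q<1$. Let $U=U_q(\lie g)$ be the complex Hopf $\ast$-algebra with generators $E_i,F_i,K_i^{\pm1}$ and
\begin{gather*}
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\\
K_i^*=K_i,\qquad E_i^*=F_iK_i,\qquad F_i^*=K_i^{-1}E_i .
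\end{gather*}
We have $S^2(u)=K_{2\rho}^{-1}uK_{2\rho}$. All $U$-modules are direct sums of finite dimensional modules of type $1$. Finite dimensional modules carry invariant inner products, antilinear in the first variable. We write $V(\mu)$ for the simple module of highest weight $\mu$. Its extremal weights are the elements of $W\mu$.

Let $U^0_\Theta$ be the span of all $K_\gamma$ with $\gamma\in Q$ and $\Theta(\gamma)=\gamma$. Let $\cB$ be the subalgebra of $U$ generated by $U^0_\Theta$, by $E_k$ and $B_k=F_k$ for $k\in X$, and by
\[
B_i=F_i-c_iT_{w_X}(E_{\tau(i)})K_i^{-1}\qquad\text{for } i\in I\setminus X .
\]
This is the algebra $B_{\mathbf c,\mathbf 0}$ of \cite{Kol14}, \cite{DK}, with the constants $s(\tau(i))$ absorbed in the parameters. We assume that the parameters are chosen such that $\cB^*=\cB$. This is possible for every Satake diagram, see \cite[Section 7]{Let02}, \cite[Section 3]{DNTY}. We have $\Delta(\cB)\subseteq\cB\otimes U$. Hence for all $i\in I$
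\begin{equation}\label{eq:cop}
\Delta(B_i)\in B_i\otimes K_i^{-1}+1\otimes F_i+\cB\otimes U^+_{>0}K_i^{-1},
\end{equation}
where $U^+_{>0}$ is spanned by the nonempty monomials in the $E_k$.

For $J=I$ or $J=J_i$ let $U_J$ be generated by $E_k,F_k,K_k^{\pm1}$ for $k\in J$. Then $\cB_J=\cB\cap U_J$ is a right coideal $\ast$-subalgebra of $U_J$ which contains $B_k$ for $k\in J$. A vector $\xi$ is called invariant under an algebra if $b\xi=\eps(b)\xi$ for all its elements $b$. The identity $b_{(1)}S(b_{(2)})=\eps(b)$ implies that
\begin{equation}\label{eq:SB}
S(b)-\eps(b)\in(\cB_J\cap\ker\eps)U_J\qquad\text{for all } b\in\cB_J .
\end{equation}

\begin{lemma}\label{lem:cyclic}
Let $M$ be a finite dimensional simple $U_J$-module with highest weight vector $v$. Then $M=\cB_Jv$ and the space of $\cB_J$-invariants has dimension at most one. If $\xi\neq0$ is invariant, then so is $\la\xi,\cdot\,\ra\in M^*$, and the highest and lowest components of $\xi$ are nonzero.
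\end{lemma}

\begin{proof}
The element $B_k-F_k$ does not lower weights, so $M=\cB_Jv$ by induction on the height. As $\la\xi,bv\ra=\eps(b)\la\xi,v\ra$, an invariant vector $\xi$ is determined by its highest component. The functional $\la\xi,\cdot\,\ra$ is invariant by \eqref{eq:SB}. Its highest component is dual to the lowest component of $\xi$.
\end{proof}

Let $\cP$ be the set of dominant weights $\mu$ for which $V(\mu)$ contains a nonzero $\cB$-invariant vector. By the lemma $\cP$ is stable under $-w_0$. We use Letzter's quantum Cartan--Helgason theorem, see \cite[Section 7]{Let02}, \cite[Section 3]{Let03}, and \cite[Section 4]{DCM} for real $q$. It states that $\cP$ is the classical set of spherical weights,
\[
\cP=\{\mu\in\lie a\mid \mu\text{ is dominant integral and }(\mu,\alpha)/(\alpha,\alpha)\in\Z\text{ for all }\alpha\in\Sigma\}.
\]
This is a free monoid whose generators $\mu_1,\dots,\mu_r$ are positive multiples of the fundamental weights of $\Sigma$.

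For $\mu\in\cP$ let $v_\mu$ be a unit lowest weight vector of $V(\mu)^*$. Let $\xi_\mu\in V(\mu)^*$ be the invariant vector with lowest component $v_\mu$. The generators of $\cB$ are homogeneous for the grading of $U$ by $Q/Q(2\Sigma)$. As $\xi_\mu$ is unique, it is homogeneous for this grading too. Hence
\begin{equation}\label{eq:weights}
\xi_\mu=\sum_{\beta\in Q^+(2\Sigma)}\xi_\mu[\beta],\qquad \wt(\xi_\mu[\beta])=-\mu+\beta .
\end{equation}

\subsection{Matrix coefficients}
Let $\cO$ be the span of the matrix coefficients $c_{x,v}(u)=\la x,uv\ra$ of finite dimensional $U$-modules. It is a Hopf $\ast$-algebra with
\[
c_{x',v'}\,c_{x,v}=c_{x\otimes x',v\otimes v'},\qquad f^*(u)=\overline{f(S(u^*))},\qquad \Delta(f)(u\otimes u')=f(uu'),
\]
and counit $\eps(f)=f(1)$. This is the usual compact quantum group with the multiplication reversed, which suits right coideals. For an orthonormal basis $(e_k)$ we have
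\begin{equation}\label{eq:unitary}
\sum_kc_{x,e_k}c_{x,e_k}^*=\|x\|^2,\qquad\sum_kc_{e_k,v}^*c_{e_k,v}=\|v\|^2 .
\end{equation}
Let $\overline\cO$ be the universal $C^*$-completion, so that $\|c_{x,v}\|\le\|x\|\|v\|$. The counit is continuous, and the Haar state $h$ is faithful on $\overline\cO$, see \cite[Section 2.7]{NT}. The algebra $U$ acts on $\cO$ by $u\act c_{x,v}=c_{x,uv}$, and
\begin{equation}\label{eq:act}
u\act(fg)=(u_{(2)}\act f)(u_{(1)}\act g),\qquad(u\act f)^*=S(u^*)\act f^* .
\end{equation}

The quantum symmetric space is
\[
\cA=\{f\in\cO\mid f(bu)=\eps(b)f(u)\text{ for all }b\in\cB,\ u\in U\}.
\]
By the coideal property and \eqref{eq:SB} it is a $\ast$-subalgebra with $\Delta(\cA)\subseteq\cA\otimes\cO$. It is spanned by the elements $c_{\xi_\mu,v}$. Hence $\cA=\bigoplus_{\mu\in\cP}\cA_\mu$ where $\cA_\mu\cong V(\mu)$ as a $U$-module. Define
\[
a_\mu=c_{\xi_\mu,v_\mu},\qquad z_\mu=a_\mu^* .
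\]
By \eqref{eq:act} the element $z_\mu$ is the highest weight vector of $\cA_\mu$ with $\eps(z_\mu)=1$. In particular $z_\mu z_{\mu'}=z_{\mu+\mu'}$.

Let $\cH$ be the space of $\cB$-invariants of $\cA$, and let $\E:\cA\to\cH$ be the $\cB$-linear projection. A basis of $\cH$ is given by the elements
\begin{equation}\label{eq:p}
p_{-w_0\mu}=\|\xi_\mu\|^{-2}c_{\xi_\mu,\xi_\mu}\in\cA_{-w_0\mu}\qquad\text{for }\mu\in\cP .
\end{equation}
They satisfy $\eps(p_\mu)=1$ and $\|p_\mu\|\le1$. The functional $\eps:\cA\to\C$ is $\cB$-linear, and right multiplication by an element of $\cH$ is $\cB$-linear by \eqref{eq:act}. Therefore
\begin{equation}\label{eq:E}
\E(f)=\eps(f)p_\mu\ \text{ for }f\in\cA_\mu,\qquad \E(fg)=\E(f)g\ \text{ for }f\in\cA,\ g\in\cH .
\end{equation}
Thus $\cH$ is a subalgebra. Restriction to the elements $K_\gamma$ is an algebra homomorphism from $\cO$ to the group algebra of the weight lattice. By Lemma \ref{lem:cyclic} it sends $p_\mu$ to a nonzero multiple of $e^\mu$ plus lower terms. Hence $\cH$ is commutative and generated by $p_{\mu_1},\dots,p_{\mu_r}$.

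\subsection{Unitary representations}
Up to a change of sides, the next definition is that of \cite{DC24}, \cite{DCDT}, except that we do not restrict the $\cB$-types.

\begin{definition}
A unitary representation of $(\cA,\cB)$ is an inner product space $H$ with $\ast$-representations of $\cA$ and $\cB$, such that $H$ is a sum of finite dimensional $\cB$-modules and
\begin{equation}\label{eq:cov}
b(f\omega)=(b_{(2)}\act f)(b_{(1)}\omega)\qquad\text{for all }b\in\cB,\ f\in\cA,\ \omega\in H .
\end{equation}
\end{definition}

We write $H^\cB$ for the space of invariants. By \eqref{eq:unitary} the algebra $\cA$ acts on $H$ by bounded operators, and by Lemma \ref{lem:cont} this action is contractive for the norm of $\overline\cO$.

\begin{lemma}\label{lem:GNS}
Let $\mathcal I$ be $\cA$ or $\cA\cap\ker\eps$. Let $L=L\circ\E$ be a linear functional on $\cA$ with $L(f^*f)\ge0$ for all $f\in\mathcal I$. Then the quotient $H_L$ of $\mathcal I$ by the radical of the form $\la f,g\ra=L(f^*g)$ is a unitary representation, with $\cA$ acting by left multiplication and $\cB$ acting by $\act$.
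\end{lemma}

\begin{proof}
The space $\mathcal I$ is a $\cB$-stable $\ast$-ideal, and \eqref{eq:cov} follows from \eqref{eq:act}. For $b\in\cB$ we have $f^*(b\act g)=b_{(1)}\act\big((S(b_{(2)})\act f^*)g\big)$. As $L$ is $\cB$-linear, this gives
\[
L(f^*(b\act g))=L((S(b)\act f^*)g)=L((b^*\act f)^*g).
\]
Hence both algebras preserve the radical and act by $\ast$-representations.
\end{proof}

\begin{definition}
The spherical unitary dual $\cS$ is the set of characters $\chi$ of $\cH$ with $\chi(\E(f^*f))\ge0$ for all $f\in\cA$, with the topology of pointwise convergence. We say that $(\cA,\cB)$ has property (T) if $\eps$ is isolated in $\cS$.
\end{definition}

The formulation in terms of almost invariant vectors is derived in Corollary \ref{cor:rigid}.

\section{Factorisation and decay of spherical vectors}\label{sec:fact}

\subsection{Satake diagrams of rank one}
The following lemma is the only information about rank one which we need. It holds uniformly for all diagrams of rank one.

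\begin{lemma}\label{lem:rankone}
Let $i\in I\setminus X$ and $J=J_i$. Let $M$ be a simple $U_J$-submodule of a finite dimensional $U$-module, generated by a lowest weight vector of weight $\nu\in\lie a$. Then $M$ has highest weight $\tl{s_i}\nu$ and is self-dual as a $U_J$-module. If $\xi\in M$ is $\cB_J$-invariant with highest component $\xi_+$ and lowest component $\xi_-$, then
\[
\|\xi_+\|^2=q^{(\rho,\tl{s_i}\nu-\nu)}\|\xi_-\|^2 .
\]
\end{lemma}

\begin{proof}
The highest weight is $w_J\nu=\tl{s_i}\nu$ because $w_X\nu=\nu$. The weight $\nu+\tl{s_i}\nu$ lies in $\lie a$ and is orthogonal to $\tl{\alpha_i}$. Hence it is orthogonal to $\alpha_k$ for all $k\in J$, and $M\cong M^*$.

We may assume $\xi\ne0$. By the formula for $S^2$, an invariant inner product on $M^*$ is given by the norm $\|\la x,\cdot\,\ra\|^2=\la x,K_{2\rho}^{-1}x\ra$. An isomorphism $M^*\to M$ is a multiple of a unitary, and by Lemma \ref{lem:cyclic} it maps $\la\xi,\cdot\,\ra$ to a nonzero multiple of $\xi$. The lowest component of $\la\xi,\cdot\,\ra$ is $\la\xi_+,\cdot\,\ra$ and the highest is $\la\xi_-,\cdot\,\ra$. Hence
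\[
\frac{\|\xi_-\|}{\|\xi_+\|}=\frac{q^{-(\rho,\tl{s_i}\nu)}\|\xi_+\|}{q^{-(\rho,\nu)}\|\xi_-\|},
\]
which is the claim.
\end{proof}

\subsection{Factorisation of extremal components}
We now multiply the ratios of Lemma \ref{lem:rankone} along a reduced expression.

\begin{proposition}\label{prop:fact}
Let $\mu\in\cP$ and let $w=\tl{s_{i_t}}\cdots\tl{s_{i_1}}$ be a reduced expression in $\tl W$. Set $\nu_k=-\tl{s_{i_k}}\cdots\tl{s_{i_1}}\mu$ for $0\le k\le t$. Then
\begin{equation}\label{eq:fact}
\|\xi_\mu[\mu-w\mu]\|^2=\prod_{k=1}^tq^{(\rho,\nu_k-\nu_{k-1})}=q^{(\rho,\mu-w\mu)} .
\end{equation}
The components of $\xi_\mu$ at extremal weights outside $-\tl W\mu$ vanish.
\end{proposition}

\begin{proof}
Fix $k\ge1$ and let $J=J_{i_k}$. As the expression is reduced, $(\nu_{k-1},\alpha_l)\le0$ for all $l\in J$. Hence the extremal vector of weight $\nu_{k-1}$ is a lowest weight vector for $U_J$. Let $M$ be the $U_J$-module which it generates. The orthogonal projection of $\xi_\mu$ onto $M$ is $\cB_J$-invariant. Extremal weight spaces are one dimensional, so the lowest and highest components of this projection are the components of $\xi_\mu$ of weight $\nu_{k-1}$ and $\nu_k$. Lemma \ref{lem:rankone} now gives the $k$-th factor of \eqref{eq:fact}.

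By \eqref{eq:weights} all weights of $\xi_\mu$ lie in $\lie a$. The last claim hence follows from the end of Section \ref{sec:W}.
\end{proof}

\subsection{Spectral radius of matrix coefficients}
In this subsection $V$ is a nontrivial simple $U$-module with unit lowest weight vector $v$ of weight $-\lambda$. For $x\in V$ we write $x_\nu$ for the component of weight $\nu$. Every weight $\nu$ of $V$ satisfies $(\nu,\nu)\le(\lambda,\lambda)$, with equality only if $\nu$ is extremal. Moreover $(\lambda,\lambda+\nu)>0$ unless $\nu=-\lambda$.

\begin{lemma}\label{lem:radius}
The spectral radius of $c_{x,v}$ in $\overline\cO$ is at most the maximum of $\|x_\nu\|$ over all extremal weights $\nu$.
\end{lemma}

\begin{proof}
Let $a=c_{x,v}$ and let $\zeta$ be a point of maximal modulus in its spectrum. Then $\zeta$ is a boundary point of the spectrum, so $(a-\zeta)(a-\zeta)^*$ is not invertible and some pure state vanishes on it. Hence there are an irreducible representation $\pi$ and a vector $\omega\ne0$ with $\pi(a)^*\omega=\bar\zeta\omega$.

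Choose $\nu$ and $y$ as in Lemma \ref{lem:comm}(2). Then $\pi(a)y^k=y^k\pi(a_k)$, where
\[
a_k=\sum_{\nu'}q^{k((\lambda,\lambda)-(\nu,\nu'))}c_{x_{\nu'},v} .
\]
As $y$ has dense range, the vector $(y^*)^k\omega$ is nonzero. It is an eigenvector of $\pi(a_k)^*$ with eigenvalue $\bar\zeta$, so $|\zeta|\le\|a_k\|$ for all $k$. We have $(\nu,\nu')\le(\lambda,\lambda)$, with equality only if $\nu'=\nu$ is extremal. Hence $a_k$ converges to $c_{x_\nu,v}$ if $\nu$ is extremal, and to $0$ otherwise. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:power}
Assume that $x_{-\lambda}=v$ and that $\|x_\nu\|<1$ for all extremal weights $\nu\ne-\lambda$. Then $\sup_n\|c_{x,v}^n\|<\infty$.
\end{proposition}

\begin{proof}
Set $t=c_{v,v}$ and
\[
g_k=\sum_{\nu\ne-\lambda}q^{k(\lambda,\lambda+\nu)}c_{x_\nu,v}\qquad\text{for }k\ge0 .
\]
Then $c_{x,v}=t+g_0$, and $tg_k=g_{k+1}t$ by Lemma \ref{lem:comm}(1). Moving all factors $t$ to the right we obtain
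\[
c_{x,v}^n=\sum_{l=0}^n\ \sum_{j_0+\dots+j_l=n-l}g_0^{j_0}g_1^{j_1}\cdots g_l^{j_l}\,t^l .
\]
A finitely supported sequence $(j_0,j_1,\dots)$ occurs at most once in this sum, because it determines $l$. As $\|t\|\le1$, it follows that
\[
\|c_{x,v}^n\|\le\prod_{k\ge0}\ \sum_{j\ge0}\|g_k^j\| .
\]
By Lemma \ref{lem:radius} each $g_k$ has spectral radius less than $1$, so each factor is finite. The norms $\|g_k\|$ tend to zero geometrically, and for large $k$ the $k$-th factor is at most $(1-\|g_k\|)^{-1}$. Hence the product converges.
\end{proof}

\subsection{The uniform estimate}
The two propositions combine to give Theorem C.

\begin{theorem}\label{thm:estimate}
We have $\sup_{\mu\in\cP}\|z_\mu\|<\infty$. If $\gamma\in\mathbb RQ$ satisfies $(\gamma,\tl{\alpha_i})<(\rho,\tl{\alpha_i})$ for all $i\in I\setminus X$, then
\begin{equation}\label{eq:estimate}
\sup_{\mu\in\cP}\ \sum_{\beta}q^{-(\gamma,\beta)}\|\xi_\mu[\beta]\|^2<\infty .
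\end{equation}
\end{theorem}

\begin{proof}
Set $x_\mu=\sum_\beta q^{-(\gamma,\beta)/2}\xi_\mu[\beta]$ and $a_\mu^\gamma=c_{x_\mu,v_\mu}$. The vector $\xi_\mu\otimes\xi_{\mu'}$ is $\cB$-invariant, so its projection onto the submodule generated by $v_\mu\otimes v_{\mu'}$ is $\xi_{\mu+\mu'}$. This projection preserves weights, and hence $a^\gamma_{\mu'}a^\gamma_\mu=a^\gamma_{\mu+\mu'}$.

By Proposition \ref{prop:fact}, a nonzero extremal component of $x_\mu$ of weight $-\mu+\beta$ has squared norm $q^{(\rho-\gamma,\beta)}$. This is less than $1$ for $\beta\in Q^+(2\Sigma)\setminus\{0\}$. By Proposition \ref{prop:power} the powers of $a^\gamma_{\mu_1},\dots,a^\gamma_{\mu_r}$ are bounded. As $\mu_1,\dots,\mu_r$ generate $\cP$, we get $\sup_\mu\|a_\mu^\gamma\|<\infty$. The case $\gamma=0$ is the first claim. Lemma \ref{lem:schur} shows that $\sup_\mu\|x_\mu\|<\infty$, which is \eqref{eq:estimate}.
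\end{proof}

\begin{remark}
If $(\gamma,\tl{\alpha_i})>(\rho,\tl{\alpha_i})$ for some $i$, then by \eqref{eq:fact} the term $\beta=\mu-\tl{s_i}\mu$ of \eqref{eq:estimate} is already unbounded. Below we only use $\gamma=\rho/2$.
\end{remark}

\section{Property (T)}\label{sec:T}

\subsection{The Mautner phenomenon}\label{sec:mautner}
Assume that $r\ge2$. Fix $i\in I\setminus X$ and set $J=J_i$. By the description of $\cP$ there are $\lambda\in\cP$ and $m>0$ such that
\begin{equation}\label{eq:lambda}
(\lambda,\alpha_k)=0\ \text{ for }k\in J,\qquad(\lambda,\alpha_j)=m\ \text{ for }j\notin J .
\end{equation}
Set $z=z_\lambda$. The element $z$ is invariant under $U_J$ and $U^0_\Theta$, and its powers are bounded by Theorem \ref{thm:estimate}.

\begin{lemma}\label{lem:weak}
For $j\notin J$ the sequence $z^n(F_j\act z)$ converges weakly to zero in every unitary representation.
\end{lemma}

\begin{proof}
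Set $a=a_\lambda$. By \eqref{eq:act} the element $F_j\act z$ is a multiple of $(E_j\act a)^*$. By Lemma \ref{lem:cont} and the Hahn--Banach theorem it suffices to show that the bounded sequence $(E_j\act a)a^n$ tends to zero under every state of $\overline\cO$. By Choquet's theorem and dominated convergence it suffices to consider pure states. So let $\pi$ be an irreducible representation, and choose $\nu$ and $y$ as in Lemma \ref{lem:comm}(2) for $V=V(\lambda)^*$.

Assume first that $\nu\ne-\lambda$. As $a^n=a_{n\lambda}$, Lemma \ref{lem:comm} gives
\[
\|\pi(a^n)y\|^2\le\|y\|^2\sum_\beta q^{2e_n(\beta)}\|\xi_{n\lambda}[\beta]\|^2,\qquad e_n(\beta)=n(\lambda,\lambda)-(\nu,-n\lambda+\beta).
\]
By the Cauchy--Schwarz inequality $e_n(\beta)\ge0$ whenever $\xi_{n\lambda}[\beta]\neq0$. For fixed $\beta$ we have $e_n(\beta)\to\infty$, because $(\lambda,\lambda+\nu)>0$. Theorem \ref{thm:estimate} bounds $\|\xi_{n\lambda}[\beta]\|^2$ by a constant multiple of $q^{(\rho,\beta)/2}$, which is summable over $Q^+(2\Sigma)$. Hence $\|\pi(a^n)y\|\to0$. As $y$ has dense range, $\pi(a^n)$ tends to zero strongly.

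Assume now that $\nu=-\lambda$. Then we can take $y=\pi(c_{v_\lambda,v_\lambda})$, and $y^*y=1$ by \eqref{eq:unitary}. Hence $y$ is unitary. Taking norms in Lemma \ref{lem:comm}(2) we see that $\pi(c_{x,x'})=0$ unless $(\lambda,\wt x-\wt x')=0$. For $\beta\in Q(2\Sigma)$ we have $(\lambda,\beta)\in2m\Z$, whereas $(\lambda,\alpha_j)=m$. By \eqref{eq:weights} the element $E_j\act a=c_{\xi_\lambda,E_jv_\lambda}$ therefore vanishes in $\pi$.
\end{proof}

\begin{proposition}\label{prop:mautner}
Let $H$ be a unitary representation and set
\[
N=\{\omega\in H\mid\la\omega',z^n\omega\ra\to0\text{ for all }\omega'\in H\}.
\]
\begin{enumerate}
\item $N$ is a $\cB$-submodule which contains $B_jH$ for all $j\notin J$.
\item $\cA_\lambda N\subseteq N$.
\item If $H^\cB=0$, then $N$ contains every vector which is invariant under $\cB_J$ and $U^0_\Theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
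(1) Let $j\notin J$ and $\omega\in H$. As $z^n$ is a highest weight vector, \eqref{eq:cop} and \eqref{eq:cov} give $B_jz^n\omega=q^{-nm}z^nB_j\omega+(F_j\act z^n)\omega$. Expanding $F_j\act z^n$ by \eqref{eq:act} we obtain
\[
z^nB_j\omega=q^{nm}B_jz^n\omega-\sum_{l=0}^{n-1}q^{(l+1)m}z^{n-1-l}(F_j\act z)z^l\omega .
\]
Pair this with $\omega'\in H$. The first term gives $q^{nm}\la B_j^*\omega',z^n\omega\ra$, which tends to zero. The sum tends to zero by Lemma \ref{lem:weak} and dominated convergence. Hence $B_jH\subseteq N$.

By \eqref{eq:cov} the $\ast$-algebras $\cB_J$ and $U^0_\Theta$ commute with $z$ on $H$, so they preserve $N$. Together with the $B_j$ for $j\notin J$ they generate $\cB$.

(2) Clearly $zN\subseteq N$. Let $f\in\cA_\lambda$ be a weight vector, and assume that $f$ and all weight vectors of greater height preserve $N$. For $k\in I$ and $\omega\in N$, relations \eqref{eq:cop} and \eqref{eq:cov} give
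\[
(F_k\act f)\omega\in B_k(f\omega)-(K_k^{-1}\act f)B_k\omega+(U^+_{>0}\act f)\cB\omega .
\]
The right hand side lies in $N$ by (1). The claim follows by downward induction on the height.

(3) Let $\omega$ be such a vector. By (1) its image in $H/N$ is invariant under all generators of $\cB$. As $H$ is a semisimple $\cB$-module without invariants, this image is zero.
\end{proof}

\subsection{Derivations of the spherical Hecke algebra}
By a derivation of $\cH$ we mean a linear map $d:\cH\to\C$ with $d(fg)=d(f)\eps(g)+\eps(f)d(g)$.

\begin{lemma}\label{lem:linear}
For every derivation $d\ne0$ there is a linear map $\ell:\lie a\to\C$ with $\ell\ne0$ and $\sup_{\mu\in\cP}|d(p_\mu)-\ell(\mu)|<\infty$.
\end{lemma}

\begin{proof}
Let $\ell:\lie a\to\C$ be linear. If $f\in\cH$ restricts to $\sum_\kappa f_\kappa e^\kappa$ on the elements $K_\gamma$, set $\partial_\ell(f)=\sum_\kappa f_\kappa\ell(w_0\kappa)$. This is a derivation. By \eqref{eq:p} we have
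\[
\partial_\ell(p_{-w_0\mu})=\ell(-w_0\mu)+\|\xi_\mu\|^{-2}\sum_\beta\ell(w_0\beta)\|\xi_\mu[\beta]\|^2 .
\]
As $\|\xi_\mu\|\ge1$, Theorem \ref{thm:estimate} with $\gamma=\rho/2$ shows that the second term is bounded in $\mu$. In particular the map $\ell\mapsto\partial_\ell$ is injective. The algebra $\cH$ has $r$ generators, so its space of derivations has dimension at most $r$. Hence every derivation is of the form $\partial_\ell$.
\end{proof}

\subsection{Products along subdiagrams of rank one}
The next lemma realises a simple restricted reflection by multiplication in $\cA$.

\begin{lemma}\label{lem:product}
Let $k\in I\setminus X$ and $\mu\in\cP$. There are finitely many elements $f_s,g_s\in\cA_\mu$ such that $e=\sum_s\eps(f_s)\eps(g_s)$ is nonzero, and such that for all $\kappa\in\cP$ with $(\kappa,\tl{\alpha_k})=0$ we have
\[
\sum_sg_sz_\kappa f_s=e\,z_{\mu+\tl{s_k}\mu+\kappa},\qquad z_\kappa f_s\in\cA_{\mu+\kappa},\qquad g_sz_\kappa\in\cA_{\mu+\kappa}.
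\]
\end{lemma}

\begin{proof}
Let $J=J_k$ and $M=U_J\act z_\mu$. This simple $U_J$-module has lowest weight $\tl{s_k}\mu$, so it is self-dual by Lemma \ref{lem:rankone}. Let $\sum_sf_s\otimes g_s\in M\otimes M$ be a nonzero $U_J$-invariant tensor. It is nondegenerate and has weight $\mu+\tl{s_k}\mu$.

The map $\eps:M\to\C$ is nonzero and $\cB_J$-linear. By the coideal property $\sum_s\eps(f_s)g_s$ is a nonzero $\cB_J$-invariant vector. By Lemma \ref{lem:cyclic} it spans the invariants of the semisimple $\cB_J$-module $M$. Hence $\eps$ does not vanish on it, that is $e\ne0$.

The element $z_\kappa$ is $U_J$-invariant. Both $z_\kappa$ and $M$ are annihilated by $E_l$ for $l\notin J$. By \eqref{eq:act} the sum $\sum_sg_sz_\kappa f_s$ is therefore annihilated by all $E_l$ for $l\in I$. It has weight $\mu+\tl{s_k}\mu+\kappa$ and counit $e$, which proves the first formula. Finally, $z_\kappa M$ and $Mz_\kappa$ both equal $U_J\act z_{\mu+\kappa}$.
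\end{proof}

\subsection{Isolation of the trivial representation}
We can now prove Theorem A.

\begin{theorem}\label{thm:T}
Assume that no irreducible component of $\Sigma$ has rank one. Then $(\cA,\cB)$ has property (T).
\end{theorem}

\begin{proof}
Suppose that $\chi_n\in\cS\setminus\{\eps\}$ converges to $\eps$, and set $\delta_n=\max_l|\chi_n(p_{\mu_l})-1|$. Along a subsequence, $(\chi_n-\eps)/\delta_n$ converges on the generators of $\cH$. It then converges on all of $\cH$ to a derivation $d\ne0$. Set $\psi(\mu)=d(p_\mu)$. By Lemma \ref{lem:linear} there are a linear map $\ell\neq0$ and a constant $C$ such that
\begin{equation}\label{eq:psi}
|\psi(\mu)-\ell(\mu)|\le C\qquad\text{for all }\mu\in\cP .
\end{equation}
We will show that $\ell(\tl{\alpha_i})=0$ for all $i\in I\setminus X$, which is a contradiction.

\smallskip
\emph{Step 1: the cocycle.} Let $L=d\circ\E$. By \eqref{eq:E} we have $L(f)=\psi(\mu)\eps(f)$ for $f\in\cA_\mu$. If $\eps(f)=0$, then
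\[
L(f^*f)=\lim_n\delta_n^{-1}\chi_n(\E(f^*f))\ge0 .
\]
Let $H=H_L$ be the unitary representation of Lemma \ref{lem:GNS} for $\mathcal I=\cA\cap\ker\eps$. For $f\in\cA$ let $\eta(f)\in H$ be the class of $f-\eps(f)$. The map $\eta$ is $\cB$-linear and surjective, and
\begin{equation}\label{eq:cocycle}
\eta(fg)=f\eta(g)+\eps(g)\eta(f).
\end{equation}
For $g\in\cH$ with $\eps(g)=0$ we have $\eps(\E(g^*))=0$, and hence $L(g^*g)=d(\E(g^*)g)=0$ by \eqref{eq:E}. As $H^\cB=\eta(\cH)$, it follows that $H^\cB=0$.

\smallskip
\emph{Step 2: the Mautner phenomenon.} Fix $i\in I\setminus X$, and let $J$, $\lambda$, $z$ and $N$ be as in Section \ref{sec:mautner}. The vector $\eta(z)$ is invariant under $\cB_J$ and $U^0_\Theta$, so it lies in $N$ by Proposition \ref{prop:mautner}(3). By Lemma \ref{lem:cyclic} we get $\eta(\cA_\lambda)=\cB\eta(z)\subseteq N$. Let $\cA'$ be the subalgebra generated by $\cA_\lambda$. Then \eqref{eq:cocycle} and Proposition \ref{prop:mautner}(2) imply that $\eta(\cA')\subseteq N$.

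\smallskip
\emph{Step 3: a neighbouring subdiagram.} By assumption there is $j\notin J$ such that $(\tl{\alpha_i},\tl{\alpha_j})<0$. Set $\lambda'=\lambda+\tl{s_j}\lambda$. Lemma \ref{lem:product} for $k=j$, $\mu=\lambda$ and $\kappa=0$ shows that $\lambda'\in\cP$ and $z_{\lambda'}\in\cA'$. The algebra $\cA'$ is a $U$-submodule, so it contains $\cA_{t\lambda'}$ for all integers $t\ge1$. By \eqref{eq:lambda} we have
\begin{equation}\label{eq:positive}
(\lambda',\tl{\alpha_i})=-\frac{2m\,(\tl{\alpha_j},\tl{\alpha_i})}{(\tl{\alpha_j},\tl{\alpha_j})}>0 .
\end{equation}

\smallskip
\emph{Step 4: the subdiagram $J_i$.} Let $\mu=t\lambda'$, and let $f_s$, $g_s$ and $e$ be given by Lemma \ref{lem:product} for $k=i$. Applying that lemma with $\kappa=n\lambda$ we obtain
\begin{align*}
\sum_s\la\eta(g_s^*),z^n\eta(f_s)\ra&=\sum_sL\big((g_s-\eps(g_s))\,z_{n\lambda}\,(f_s-\eps(f_s))\big)\\
&=e\big(\psi(\mu+\tl{s_i}\mu+n\lambda)-2\psi(\mu+n\lambda)+\psi(n\lambda)\big).
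\end{align*}
By Steps 2 and 3 we have $\eta(f_s)\in N$, so the left hand side tends to zero as $n\to\infty$. As $e\ne0$, the bound \eqref{eq:psi} gives $|\ell(\tl{s_i}\mu-\mu)|\le4C$. This holds for all $t$, and hence $\ell(\tl{s_i}\lambda'-\lambda')=0$. By \eqref{eq:positive} this means that $\ell(\tl{\alpha_i})=0$.
\end{proof}

\subsection{Rigidity of quantum symmetric spaces}
Let $\overline\cA$ be the closure of $\cA$ in $\overline\cO$. A completely positive map $\Phi$ of $\overline\cA$ is equivariant if $\Delta\circ\Phi=(\Phi\otimes\id)\circ\Delta$. It then acts on each $\cA_\mu$ by a scalar $\varphi(\mu)$. An equivariant Markov semigroup is a strongly continuous one parameter semigroup of unital maps of this kind.

\begin{corollary}\label{cor:rigid}
Assume that no irreducible component of $\Sigma$ has rank one. Then there is $C>0$ such that the following hold.
\begin{enumerate}
\item Let $H$ be a unitary representation and let $\omega\in H^\cB$ be a unit vector. There is a vector $\omega_0$ in the closure of $H^\cB$ with $f\omega_0=\eps(f)\omega_0$ for all $f\in\cA$ and
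\[
\|\omega-\omega_0\|^2\le C\sum_{l=1}^r\operatorname{Re}\big(1-\la\omega,p_{\mu_l}\omega\ra\big).
\]
\item Every equivariant unital completely positive map $\Phi$ of $\overline\cA$ satisfies
\[
\|\Phi-\id\|_{cb}\le2C\sum_{l=1}^r\operatorname{Re}\big(1-\varphi(\mu_l)\big).
\]
\item Every equivariant Markov semigroup on $\overline\cA$ has a bounded generator.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Every $\chi\in\cS$ satisfies $|\chi(p_\mu)|\le1$. By Theorem \ref{thm:T} there is hence $C>0$ such that $C\sum_l\operatorname{Re}(1-\chi(p_{\mu_l}))\ge1$ for all $\chi\in\cS\setminus\{\eps\}$.

For $\omega'\in H^\cB$ the map $f\mapsto f\omega'$ is $\cB$-linear. Hence the compression of $f\in\cA$ to $H^\cB$ is $\E(f)$. It follows that $\cH$ generates a commutative $C^*$-algebra on the closure of $H^\cB$, and that $\E(f^*f)$ is positive in it. The spectrum of this $C^*$-algebra is therefore a subset of $\cS$. Let $\omega_0$ be the image of $\omega$ under the spectral projection at $\eps$. Integration against the spectral measure of $\omega$ gives the inequality. If $\eps(f)=0$, then $\|f\omega_0\|^2=\eps(\E(f^*f))\|\omega_0\|^2=0$.

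(2) The state $L=\eps\circ\Phi$ satisfies $L=L\circ\E$ and $\Phi=(L\otimes\id)\circ\Delta$. Apply (1) to the class $\omega$ of $1$ in the representation $H_L$ for $\mathcal I=\cA$. The vector $\omega-\omega_0$ is orthogonal to $\omega_0$, so $L$ is the sum of $\|\omega_0\|^2\eps$ and a positive functional of norm $\|\omega-\omega_0\|^2$. Hence $\|\Phi-\id\|_{cb}\le\|L-\eps\|\le2\|\omega-\omega_0\|^2$.

(3) By (2) the semigroup is norm continuous.
\end{proof}

By \cite{DFY} the assumption on $\Sigma$ cannot be dropped. Classically, the rank one groups $Sp(n,1)$ for $n\ge2$ and $F_{4(-20)}$ also have property (T), see \cite{Kos}. Our proof needs a neighbouring subdiagram and does not cover these cases.

\begin{conjecture}
Property (T) holds for the rank one Satake diagrams of type $CII$ with $|I|\ge3$ and of type $FII$.
\end{conjecture}

\appendix
\section{Calculations with matrix coefficients}\label{app}

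Let $V$ be a simple $U$-module with unit lowest weight vector $v$ of weight $-\lambda$. The following relations are due to Soibelman, see \cite[Chapter 3]{KS}.

\begin{lemma}\label{lem:comm}
\begin{enumerate}
\item If $x\in V$ has weight $\nu$, then $c_{v,v}c_{x,v}=q^{(\lambda,\lambda+\nu)}c_{x,v}c_{v,v}$.
\item Let $\pi$ be an irreducible representation of $\overline\cO$. Among all weight vectors $x_0\in V$ with $\pi(c_{x_0,v})\ne0$ choose one of maximal weight $\nu$, and set $y=\pi(c_{x_0,v})$. Then $y$ has dense range, and
\[
\pi(c_{x,x'})\,y=q^{-(\lambda,\wt x')-(\nu,\wt x)}\,y\,\pi(c_{x,x'})
\]
for all weight vectors $x,x'$ of any finite dimensional module $V'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The braiding $V\otimes V'\to V'\otimes V$ is the flip composed with $\Pi\,\Xi$. Here $\Pi$ multiplies $x\otimes x'$ by $q^{(\wt x,\wt x')}$, and $\Xi-1$ is a sum of terms which lower the weight in the first factor and raise it in the second. Hence the braiding sends $v\otimes x'$ to $q^{-(\lambda,\wt x')}x'\otimes v$. Its adjoint sends $x\otimes x_0$ to $q^{(\wt x_0,\wt x)}\big(x_0\otimes x+\sum x_0^+\otimes x^-\big)$, where $\wt x_0^+>\wt x_0$ and $\wt x^-<\wt x$. As the braiding is $U$-linear, any weight vector $x_0\in V$ satisfies
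\[
q^{-(\lambda,\wt x')}c_{x_0,v}c_{x,x'}=q^{(\wt x_0,\wt x)}\Big(c_{x,x'}c_{x_0,v}+\sum c_{x^-,x'}c_{x_0^+,v}\Big).
\]
For $x=x'=v$ the sum is empty, which gives (1). In (2) a vector $x_0$ exists by \eqref{eq:unitary}, and the sum vanishes in $\pi$ by maximality. The resulting relation shows that the closure of the range of $y$ is invariant, so it is the whole space.
\end{proof}

\begin{lemma}\label{lem:schur}
For all $x\in V$ we have $\|x\|^2\le\|c_{x,v}\|^2\prod_{\alpha>0}(1-q^{(2\rho,\alpha)})^{-1}$, where the product is over the positive roots of $\lie g$.
\end{lemma}

\begin{proof}
By \eqref{eq:act}, the invariance of $h$ and Schur's lemma, the form $(v',v'')\mapsto h(c_{x,v''}c_{x,v'}^*)$ is a multiple of $\la v',K_{2\rho}v''\ra$. The multiple is determined by \eqref{eq:unitary}, and we obtain
\[
\|c_{x,v}\|^2\ge h(c_{x,v}c_{x,v}^*)=\|x\|^2\,q^{-(2\rho,\lambda)}/\operatorname{Tr}_V(K_{2\rho}).
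\]
Comparison with the character of a Verma module shows that $q^{(2\rho,\lambda)}\operatorname{Tr}_V(K_{2\rho})$ is at most the stated product.
\end{proof}

The last lemma is a standard consequence of coamenability.

\begin{lemma}\label{lem:cont}
Every $\ast$-representation $\pi$ of $\cA$ by bounded operators on a Hilbert space satisfies $\|\pi(f)\|\le\|f\|$.
\end{lemma}

\begin{proof}
Consider $\theta=(\pi\otimes\id)\circ\Delta$, with values in the minimal tensor product of the bounded operators with $\overline\cO$. The slice map $\id\otimes h$ is faithful, and $(\id\otimes h)\theta(f)=h(f)1$. Hence $h$ extends to a faithful state on the closure of $\theta(\cA)$. Therefore $\|\theta(f)\|$ is the norm of $f$ in the GNS representation of $h|_\cA$, which is at most $\|f\|$. The claim follows because $\pi=(\id\otimes\eps)\circ\theta$.
\end{proof}

\begin{thebibliography}{DNTY19}

\bibitem[Ara17]{Ara17} Y.~Arano, \emph{Comparison of unitary duals of Drinfeld doubles and complex semisimple Lie groups}, Comm. Math. Phys. \textbf{351} (2017).

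\bibitem[Ara18]{Ara18} Y.~Arano, \emph{Unitary spherical representations of Drinfeld doubles}, J. Reine Angew. Math. \textbf{742} (2018).

\bibitem[ALW18]{ALW} Y.~Arano, T.~de Laat and J.~Wahl, \emph{Howe--Moore type theorems for quantum groups and rigid $C^*$-tensor categories}, Compos. Math. \textbf{154} (2018).

\bibitem[BHV08]{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.

\bibitem[DFW21]{DFW} B.~Das, U.~Franz and X.~Wang, \emph{Invariant Markov semigroups on quantum homogeneous spaces}, J. Noncommut. Geom. \textbf{15} (2021).

\bibitem[DC24]{DC24} K.~De Commer, \emph{Quantisation of semisimple real Lie groups}, preprint, 2024.

\bibitem[DD24]{DCDT} K.~De Commer and J.~R.~Dzokou Talla, \emph{Quantum $SL(2,\mathbb R)$ and its irreducible representations}, J. Operator Theory \textbf{91} (2024).

\bibitem[DFY14]{DFY} K.~De Commer, A.~Freslon and M.~Yamashita, \emph{CCAP for universal discrete quantum groups}, Comm. Math. Phys. \textbf{331} (2014).

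\bibitem[DM20]{DCM} K.~De Commer and M.~Matassa, \emph{Quantum flag manifolds, quantum symmetric spaces and their associated universal $K$-matrices}, Adv. Math. \textbf{366} (2020), arXiv:1809.08471.

\bibitem[DNTY19]{DNTY} K.~De Commer, S.~Neshveyev, L.~Tuset and M.~Yamashita, \emph{Ribbon braided module categories, quantum symmetric pairs and Knizhnik--Zamolodchikov equations}, Comm. Math. Phys. \textbf{367} (2019).

\bibitem[DK19]{DK} L.~Dobson and S.~Kolb, \emph{Factorisation of quasi $K$-matrices for quantum symmetric pairs}, Selecta Math. (N.S.) \textbf{25} (2019), arXiv:1804.02912.

\bibitem[HM79]{HM} R.~Howe and C.~Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979).

\bibitem[Kaz67]{Kaz} D.~Kazhdan, \emph{Connection of the dual space of a group with the structure of its closed subgroups}, Funct. Anal. Appl. \textbf{1} (1967).

\bibitem[Kol14]{Kol14} S.~Kolb, \emph{Quantum symmetric Kac--Moody pairs}, Adv. Math. \textbf{267} (2014).

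\bibitem[KS98]{KS} L.~Korogodski and Ya.~Soibelman, \emph{Algebras of functions on quantum groups: Part I}, Math. Surveys Monogr. 56, Amer. Math. Soc., 1998.

\bibitem[Kos69]{Kos} B.~Kostant, \emph{On the existence and irreducibility of certain series of representations}, Bull. Amer. Math. Soc. \textbf{75} (1969).

\bibitem[Let02]{Let02} G.~Letzter, \emph{Coideal subalgebras and quantum symmetric pairs}, New directions in Hopf algebras, MSRI Publ. 43, Cambridge Univ. Press, 2002.

\bibitem[Let03]{Let03} G.~Letzter, \emph{Quantum symmetric pairs and their zonal spherical functions}, Transform. Groups \textbf{8} (2003).

\bibitem[Let04]{Let04} G.~Letzter, \emph{Quantum zonal spherical functions and Macdonald polynomials}, Adv. Math. \textbf{189} (2004).

\bibitem[Mau57]{Mau} F.~Mautner, \emph{Geodesic flows on symmetric Riemann spaces}, Ann. of Math. \textbf{65} (1957).

\bibitem[NT13]{NT} S.~Neshveyev and L.~Tuset, \emph{Compact quantum groups and their representation categories}, Cours Sp\'ecialis\'es 20, Soc. Math. France, 2013.

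\bibitem[PV15]{PV} S.~Popa and S.~Vaes, \emph{Representation theory for subfactors, $\lambda$-lattices and $C^*$-tensor categories}, Comm. Math. Phys. \textbf{340} (2015).

\bibitem[Sha00]{Sha} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000).

\bibitem[WZ23]{WZ} W.~Wang and W.~Zhang, \emph{An intrinsic approach to relative braid group symmetries on $\imath$quantum groups}, Proc. Lond. Math. Soc. \textbf{127} (2023).

\end{thebibliography}

\end{document}
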